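\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,a4wide,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\title[Noncommutative ergodic theorem for amenable groups]{A short proof of the noncommutative ergodic theorem for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the maximal inequality and the pointwise ergodic theorem of Cadilhac and Wang for actions of amenable groups on semifinite von Neumann algebras. The weak type $(1,1)$ inequality is obtained by running Cuculescu's construction along Poisson processes on the group. It needs no tiling, no Calder\'on--Zygmund decomposition, no transference and no earlier maximal theorem, and the group need not be unimodular.

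The argument applies to every tempered F\o lner sequence, as in Lindenstrauss's classical theorem.
\end{abstract}

\maketitle

\section{Introduction}

By Birkhoff's theorem, the time averages of an integrable function under a measure-preserving transformation converge almost everywhere. For the action of a group, intervals of time are replaced by almost invariant sets, and the answer depends on how these sets grow. Calder\'on \cite{Cal53} obtained convergence under a doubling condition, which many amenable groups cannot meet. Lindenstrauss \cite{Lin01} proved it along all \emph{tempered} F\o lner sequences, and these exist in every amenable group.

The corresponding theory for von Neumann algebras began with Lance \cite{Lan76}. For a single transformation, the maximal inequality is due to Yeadon \cite{Yea77} in $L_1$ and to Junge and Xu \cite{JX07} in $L_p$. Hong, Liao and Wang \cite{HLW21} treated groups with a doubling condition, and Cadilhac and Wang \cite{CW22} reached all amenable groups. They use Ornstein--Weiss quasi-tilings to build so-called \emph{admissible} F\o lner sequences together with a filtration. They then compare averages with martingales through a square function, which is estimated by a non-doubling Calder\'on--Zygmund decomposition. A much simpler route was found by Chakraborty, Xia and Zacharias \cite{CXZ25} for unimodular groups. Along a subsequence of a two-sided F\o lner sequence, they dominate the averages by Ces\`aro means of a random walk, and then apply the theorems of Yeadon and Junge--Xu.

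In this paper we prove the general theorem directly. Throughout, $G$ is a locally compact second countable group with a right Haar measure, written $dg$ or $|\cdot|$. It acts by a w*-continuous action $\alpha$ of trace-preserving $*$-automorphisms on a von Neumann algebra $\M$ with a normal semifinite faithful trace $\tau$. Given compact sets $F_n\subset G$ of positive measure, we put
\[
A_n(x):=\frac1{|F_n|}\int_{F_n}\alpha_g(x)\,dg,\qquad n\ge1 .
\]

\begin{thm}\label{thm:main}
Let $G$ be amenable and let $(F_n)$ be a tempered F\o lner sequence; every F\o lner sequence has such a subsequence.
\begin{enumerate}
\item The sequence $(A_n)$ is of weak type $(1,1)$, and of strong type $(p,p)$ for $1<p\le\infty$.
\item Let $x\in L_p(\M)$, and let $P$ be the projection onto the fixed points of $\alpha$. Then $A_n(x)\to Px$ bilaterally almost uniformly if $1\le p<2$, and almost uniformly if $2\le p<\infty$.
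\end{enumerate}
\end{thm}

Admissible sequences are tempered (Proposition \ref{prop:tempered}), so this contains the main theorem of \cite{CW22} in both of its forms (Theorems 1.1 and 2.12 there). To our knowledge, the noncommutative statement for all tempered sequences is new.

The proof combines two known ideas.
\begin{itemize}
\item From Lindenstrauss's random covering lemma \cite{Lin01} (see also \cite[Section 4]{NT10}) we take the selection rule. Translates of $F_n$ are sampled by a Poisson process of intensity $1/|F_n|$, largest index first, and each selected translate excludes the translates of lower index that meet it.
\item From Cuculescu \cite{Cuc71} and Yeadon \cite{Yea77} we take the way of stopping an operator: compress it by the projection that is still available, and take a spectral projection of the result.
\end{itemize}
Our contribution is to notice that the two fit together. A given translate meets only finitely many sampled ones. Exclusion can therefore be expressed by a finite join of projections, whose trace is at most the sum of their traces. It also makes the projections attached to overlapping sampled translates of different indices exactly orthogonal, so there are no cross terms to estimate. Finally, the stationarity of the Poisson processes takes the place of transference.

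Section \ref{sec:prelim} fixes the notation and gives the standard reduction of Theorem \ref{thm:main} to a maximal inequality. Section \ref{sec:tempered} contains two elementary facts on tempered sequences. The maximal inequality is proved in Section \ref{sec:max}, which depends only on the definitions.

\section{Preliminaries and scheme of the proof}\label{sec:prelim}

\subsection{Noncommutative integration}

We write $L_p=L_p(\M)$ and refer to \cite{PX03} for these spaces. The action $\alpha$ extends to a strongly continuous isometric action on $L_p$ for $1\le p<\infty$. The maps $A_n$ are positive and unital on $L_1+\M$, and contractive on each $L_p$. For projections $e_i$ we have $\tau(\bigvee_i e_i)\le\sum_i\tau(e_i)$. Every $z\in L_p$ can be written
\begin{equation}\label{eq:four}
z=z_1-z_2+i(z_3-z_4),\qquad z_j\ge0,\quad \norm{z_j}_p\le\norm z_p .
\end{equation}

The sequence $(A_n)$ is of \emph{weak type} $(1,1)$ if, for some constant $c$ and all $x\in L_1$ and $\lambda>0$, there is a projection $e$ with $\tau(1-e)\le c\norm x_1/\lambda$ and $\sup_n\norm{eA_n(x)e}_\infty\le\lambda$. It is of \emph{strong type} $(p,p)$ if, for some constant $c_p$ and all $x\in L_p^+$, there is $a\in L_p^+$ with $\norm a_p\le c_p\norm x_p$ and $A_n(x)\le a$ for all $n$. This is equivalent to boundedness from $L_p$ to $L_p(\M;\ell_\infty)$.

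A sequence $(y_n)$ tends to $y$ \emph{almost uniformly} (a.u.) if there are projections $e$, with $\tau(1-e)$ arbitrarily small, such that $\norm{(y_n-y)e}_\infty\to0$. \emph{Bilateral almost uniform} (b.a.u.) convergence is the weaker notion defined with $\norm{e(y_n-y)e}_\infty$.

\subsection{Amenable groups and tempered sequences}

\begin{definition}
Let $(F_n)_{n\ge1}$ be compact subsets of $G$ of positive measure. They form a \emph{F\o lner sequence} if $|F_nK\setminus F_n|/|F_n|\to0$ for every compact $K\subset G$. They are \emph{tempered}, with constant $C$, if
\begin{equation}\label{eq:tempered}
|E_n|\le C|F_n|\quad\text{for all }n,\qquad\text{where}\quad E_n:=\bigcup_{k<n}F_nF_k^{-1}.
\end{equation}
\end{definition}

Condition \eqref{eq:tempered} is Shulman's condition as used in \cite{Lin01}, written for a right Haar measure. The group $G$ is amenable exactly when it has a F\o lner sequence \cite{EG67}.

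In \cite{CW22}, F\o lner sequences are required to satisfy $|\partial_K(F_n)|/|F_n|\to0$, where $\partial_K(F)$ is the union of the translates $gK$ meeting both $F$ and its complement. This implies our condition, since $FK\setminus F\subset\partial_{K\cup\{1_G\}}(F)$, and it passes to subsequences. Theorem \ref{thm:main} thus holds with either convention.

\subsection{Reduction to a maximal inequality}

Everything rests on the following estimate, in which $G$ need not be amenable.

\begin{thm}\label{thm:max}
Let $(F_n)$ be tempered with constant $C$. For every $x\in L_1^+$ and $\lambda>0$ there is a projection $e\in\M$ such that
\[
\tau(1-e)\le 24(1+C)\frac{\norm x_1}{\lambda}\qquad\text{and}\qquad eA_n(x)e\le\lambda\quad\text{for all }n\ge1 .
\]
\end{thm}

The passage to Theorem \ref{thm:main} is standard (compare \cite{JX07,HLW21,CL21,CW22}), and we include it for completeness. The existence of tempered subsequences is Proposition \ref{prop:tempered}(1).

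\subsubsection*{\emph{1)} Weak and strong type}
Theorem \ref{thm:max} and \eqref{eq:four} give the weak type $(1,1)$. By the interpolation theorem \cite[Theorem 3.1]{JX07}, a sequence of positive linear maps on $L_1+\M$ that is of weak type $(1,1)$ and uniformly bounded on $\M$ is of strong type $(p,p)$ for $1<p\le\infty$. This proves assertion (1). Interpolation is not used for assertion (2).

\subsubsection*{\emph{2)} Convergence on a dense subspace}
On $L_2$, let $P$ be the orthogonal projection onto the fixed vectors. Its kernel is the closed span of the elements $y-\alpha_g(y)$ with $y\in L_1\cap\M$ and $g\in G$. By right invariance,
\[
\norm{A_n(y-\alpha_g(y))}_s\le\frac{2|F_ng\setminus F_n|}{|F_n|}\norm y_s\longrightarrow0,\qquad s=2,\infty .
\]
Hence $\norm{A_n(x)-Px}_\infty\to0$ on a dense subspace of $L_2$, and $A_n\to P$ strongly on $L_2$. The latter gives $\norm{Px}_p\le\norm x_p$ on $L_2\cap L_p$ by duality, so $P$ extends to a contraction on $L_p$ for $1\le p<\infty$. The extension is a projection onto the fixed points, because a fixed element of $L_p$ is a limit of spectral truncations that are fixed and lie in $L_2$.

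\subsubsection*{\emph{3)} Banach principle}
Fix $1\le p<\infty$. Write $[y]_e=\norm{eye}_\infty$ if $p<2$, and $[y]_e=\norm{ye}_\infty$ if $p\ge2$. We claim that for $z\in L_p$ and $t>0$ there is a projection $e$ with
\begin{equation}\label{eq:weakp}
\tau(1-e)\le c\,t^{-p}\norm z_p^p,\qquad \sup_n\,[A_n(z)-Pz]_e\le9t,
\end{equation}
where $c$ depends only on $C$. Functional calculus and the Kadison--Schwarz inequality give
\begin{align*}
A_n(z)&\le t+t^{1-p}A_n(z^p) &&\text{if } z\ge0,\\
|A_n(z)|^2\le A_n(|z|^2)&\le t^2+t^{2-p}A_n(|z|^p) &&\text{if } p\ge2 .
\end{align*}
Apply Theorem \ref{thm:max} with $\lambda=t^p$, either to $|z|^p$ if $p\ge2$, or to the four elements $z_j^p$ from \eqref{eq:four} if $p<2$. The meet of the resulting projections with $\Ind_{[0,t]}(|Pz|)$ satisfies \eqref{eq:weakp}, by Chebyshev's inequality for $Pz$.

Now suppose that $x_j\to x$ in $L_p$ and that assertion (2) holds for each $x_j$. Let $\e>0$. After passing to a subsequence, \eqref{eq:weakp} and the assumption provide projections $e_j$, $j\ge1$, with
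\[
\tau(1-e_j)\le2^{-j}\e,\qquad \sup_n\,[(A_n-P)(x-x_j)]_{e_j}\le1/j,\qquad \lim_n\,[(A_n-P)x_j]_{e_j}=0 .
\]
Then $e=\bigwedge_je_j$ satisfies $\tau(1-e)\le\e$ and $[(A_n-P)x]_e\to0$. So the set of elements satisfying (2) is closed in $L_p$. By step 2), a.u.\ convergence holds on all of $L_2$. Since $L_2\cap L_p$ is dense in $L_p$, assertion (2) follows for every $p$. \qed

\subsection{Further remarks}

Applied to right translation on $L_\infty(G)\overline\otimes\M$, Theorem \ref{thm:max} gives the operator-valued Hardy--Littlewood inequality of \cite[Theorem 2.10]{CW22}. The earlier proofs have by-products that ours does not recover, namely the square function and jump estimates of \cite{CW22} and the domination inequality of \cite{CXZ25}.

\section{Existence of tempered F\o lner sequences}\label{sec:tempered}

The first assertion below is from \cite{Lin01}. The second serves only to compare Theorem \ref{thm:main} with \cite{CW22}.

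\begin{prop}\label{prop:tempered}
\emph{(1)} Every F\o lner sequence has a subsequence that is tempered with constant $2$.

\emph{(2)} Every admissible F\o lner sequence in the sense of \cite[Definition 2.11]{CW22} is tempered with constant $2$.
\end{prop}

\begin{proof}
(1) Given $n_1<\dots<n_{j-1}$, put $K=\bigcup_{i<j}F_{n_i}^{-1}$ and choose $n_j>n_{j-1}$ with $|F_{n_j}K|\le2|F_{n_j}|$.

(2) For each $n$, admissibility provides a compact set $B$ and a set $Q$ of finite positive measure (an admissible atom of the $n$-th partition) such that $Q$ lies in a left translate of $B$ and
\[
|\partial_B(F_n)|\le|F_n|,\qquad |QF_k\setminus Q|\le|Q|/2\quad\text{for }k<n .
\]
If $k<n$ and $g\in F_k$, then $Qg$ meets $Q$, so $g^{-1}\in Q^{-1}Q\subset B^{-1}B$. Thus $E_n\subset F_nB^{-1}B$. The latter set is a union of left translates of $B$ that meet $F_n$, so it lies in $F_n\cup\partial_B(F_n)$.
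\end{proof}

\section{The maximal inequality}\label{sec:max}

\subsection{Poisson processes}

Let $\mu$ be a Radon measure on $G$. A \emph{Poisson process} of intensity $\mu$ is a random locally finite family $\omega$ of points of $G$ such that the numbers of points in disjoint Borel sets $B_i$ are independent Poisson variables with means $\mu(B_i)$. Points are always counted with multiplicity. Such a process exists, its law is determined by $\mu$, and its points can be enumerated measurably \cite[Chapters 3 and 6]{LP18}. For a compact set $K$ and a measurable function $\phi\ge0$,
\begin{align}
\Eb\sum_{h\in\omega\cap K}\phi(h)&=\int_K\phi\,d\mu,\label{eq:P1}\\
\Eb\Big[\Ind_{\{\#(\omega\cap K)=1\}}\sum_{h\in\omega\cap K}\phi(h)\Big]&=\exp(-\mu(K))\int_K\phi\,d\mu .\label{eq:P2}
\end{align}
Both identities follow from the definition when $\phi$ is an indicator function, and then in general by linearity and monotone convergence. By Fubini's theorem they remain true for a random function $\phi$ independent of $\omega$, with $\Eb\phi$ on the right-hand side.

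\subsection{Random Cuculescu projections}

Let $(F_n)$ satisfy \eqref{eq:tempered}. Fix a positive $x\in L_1\cap\M$, a level $\lambda>0$ and an integer $N\ge1$. Let $\omega=(\omega_1,\dots,\omega_N)$ be independent Poisson processes on $G$, where $\omega_n$ has intensity $dg/|F_n|$. For $g\in G$ and $n=N,N-1,\dots,1$ in turn, define random projections in $\M$ by
\begin{equation}\label{eq:def}
q_n(g):=1-\bigvee_{m>n}\ \bigvee_{h\in\omega_m\cap E_mg}p_m(h),\qquad
p_n(g):=\Ind_{(\lambda,\infty)}\big(q_n(g)\,\alpha_{g^{-1}}(A_n(x))\,q_n(g)\big).
\end{equation}
Thus $q_1(g)\le\dots\le q_N(g)=1$ and $p_n(g)\le q_n(g)$. We abbreviate $p_n=p_n(1_G)$ and $q_n=q_n(1_G)$.

One may think of $p_n(g)$ as attached to the translate $g^{-1}F_n$. For $m>n$, this translate can meet $h^{-1}F_m$ only if $h\in E_mg$. The routine check of measurability is given in Remark \ref{rem:meas}.

\begin{lem}\label{lem:proj}
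The projections \eqref{eq:def} have the following properties.
\begin{enumerate}
\item The function $p_n(\cdot)$ is independent of $\omega_n$.
\item For every $h\in G$, $p_n(h)$ has the same law as $\alpha_{h^{-1}}(p_n)$.
\item If $n<m$, $g\in F_n$ and $h\in\omega_m\cap F_m$, then $p_n(g)\,p_m(h)=0$.
\item $\lambda\tau(p_n)\le\tau(A_n(x)p_n)$ and $(q_n-p_n)A_n(x)(q_n-p_n)\le\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It depends only on $\omega_{n+1},\dots,\omega_N$.

(2) Show the dependence on $\omega$ by a superscript. Downward induction in \eqref{eq:def} gives $p_n^{\omega h}(gh)=\alpha_{h^{-1}}(p_n^\omega(g))$. Take $g=1_G$, and note that $\omega h$ has the same law as $\omega$ because the intensities are right invariant.

(3) We have $h=(hg^{-1})g\in E_mg$. So $p_m(h)\le1-q_n(g)$, whereas $p_n(g)\le q_n(g)$.

(4) This is the spectral theorem for $q_nA_n(x)q_n$, together with $p_n\le q_n$.
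\end{proof}

\subsection{Weak $(1,1)$ boundedness}

\begin{prop}\label{prop:finite}
For $x$, $\lambda$ and $N$ as above, there is a projection $e\in\M$ with $\tau(1-e)\le3(1+C)\norm x_1/\lambda$ and $eA_n(x)e\le\lambda$ for all $n\le N$.
\end{prop}

\begin{proof}
Consider the random projection
\[
e:=q_1\wedge\bigwedge_{n\le N}(1-p_n).
\]
Since $e\le q_n-p_n$, Lemma \ref{lem:proj}(4) gives $eA_n(x)e\le\lambda$ for all $n\le N$ and all $\omega$. Put $t_n=\Eb\tau(p_n)$. By Lemma \ref{lem:proj}(1) and (2), \eqref{eq:P1} and \eqref{eq:tempered},
\begin{equation}\label{eq:upper}
\Eb\tau(1-e)\le\sum_n\Eb\Big[\tau(p_n)+\sum_{h\in\omega_n\cap E_n}\tau(p_n(h))\Big]
=\sum_n\Big(1+\frac{|E_n|}{|F_n|}\Big)t_n\le(1+C)\sum_nt_n .
\end{equation}

To bound $\sum_nt_n$, let $s_n:=p_n(h)$ if $\omega_n\cap F_n$ consists of exactly one point $h$, and $s_n:=0$ otherwise. By Lemma \ref{lem:proj}(3), the projections $s_1,\dots,s_N$ are pairwise orthogonal, so
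\[
\sum_n\tau(xs_n)\le\norm x_1 .
\]
On the other hand, \eqref{eq:P2} and parts (1), (2) and (4) of the lemma, used in this order, give
\begin{align*}
\exp(1)\,\Eb\tau(xs_n)&=\frac1{|F_n|}\int_{F_n}\Eb\tau\big(x\,p_n(h)\big)\,dh
=\frac1{|F_n|}\int_{F_n}\Eb\tau\big(\alpha_h(x)\,p_n\big)\,dh\\
&=\Eb\tau\big(A_n(x)\,p_n\big)\ \ge\ \lambda t_n .
\end{align*}
Hence $\sum_nt_n\le3\norm x_1/\lambda$. By \eqref{eq:upper}, some realization of $e$ has the required trace.
\end{proof}

It remains to remove the two truncations, by the usual weak compactness argument (compare \cite{Yea77}).

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $x\in L_1^+$ and $x_N=\min(x,N)$. Apply Proposition \ref{prop:finite} to $x_N$, $\lambda/4$ and $N$. Since $x_k\le x_N$ for $k\le N$, we get projections $e_N$ with
\[
\tau(1-e_N)\le12(1+C)\norm x_1/\lambda,\qquad \norm{A_n(x_k)^{1/2}e_N}_\infty\le\sqrt\lambda/2\quad\text{for }n,k\le N .
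\]
Let $w$ be a w*-cluster point of $(e_N)$, so that $0\le w\le1$. The norm on $\M$ and the trace on $\M^+$ are w*-lower semicontinuous. Therefore $w$ satisfies the same two bounds, now for all $n$ and $k$.

Set $e=\Ind_{[1/2,1]}(w)$. Then $1-e\le2(1-w)$, which gives the bound on $\tau(1-e)$. Also $e=wv$ for some $v\in\M$ with $\norm v_\infty\le2$, so $eA_n(x_k)e\le\lambda$. Since $A_n(x_k)\to A_n(x)$ in $L_1$ as $k\to\infty$, we conclude that $eA_n(x)e\le\lambda$ for every $n$.
\end{proof}

\begin{rem}[Measurability]\label{rem:meas}
The joins in \eqref{eq:def} are finite because $E_m$ is compact, and $\tau(p_n(g))\le\norm x_1/\lambda$. So $p_n(g)$ and $1-q_n(g)$ lie in $L_1\cap\M$. We check that they are Bochner measurable as $L_1$-valued functions of $(\omega,g)$, which justifies the uses of Fubini's theorem above.

The map $g\mapsto\alpha_{g^{-1}}(A_n(x))$ is continuous. For functions with values in $L_1\cap\M$, measurability is preserved by sums and pointwise $L_1$-limits. It is also preserved by products, since multiplication is $L_1$-continuous on each of the closed sets $\{y\in L_1:\norm y_\infty\le R\}$. For $t>0$, choose polynomials $Q_k$ converging pointwise and locally boundedly on $[0,\infty)$ to $s\mapsto s^{-1}\Ind_{(t,\infty)}(s)$. Then $yQ_k(y)\to\Ind_{(t,\infty)}(y)$ in $L_1$ for every positive $y\in L_1\cap\M$, by dominated convergence. Finally, the join of finitely many projections of finite trace, with sum $y$, is the $L_1$-limit of $\Ind_{(1/k,\infty)}(y)$. The claim follows by downward induction on $n$.
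\end{rem}

\end{document}
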